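# Spanning subgraphs of pseudorandom graphs under the clique-factor condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Kohayakawa, Morris and Person proved that an $(n,d,\lambda)$-graph with $t\mid n$ and $\lambda\le\varepsilon d^t/n^{t-1}$ has a $K_t$-factor. Morris later weakened the condition to $\lambda\le\varepsilon d^{t-1}/n^{t-2}$. We show that Morris's condition forces *every* $n$-vertex graph of maximum degree at most $t-1$, and that a one-sided density condition suffices. We also show that $\lambda\le\varepsilon(d/n)^{k+1/2}n$ forces the $k$th power of a Hamilton cycle, and that this is optimal up to the constant for $k=2,3$.

## 1. Introduction

Throughout, $G$ is a graph on a set $V$ of $n\ge3$ vertices, and $0<p\le1$. We call $G$

- *$(p,\beta)$-bijumbled* if $|e(X,Y)-p|X||Y||\le\beta\sqrt{|X||Y|}$ for all $X,Y\subseteq V$;
- *$(p,\beta)$-jumbled* if $|e(X)-p\binom{|X|}2|\le\beta|X|$ for all $X\subseteq V$;
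- *$(p,m)$-dense* if $e(X,Y)\ge p|X||Y|$ for all disjoint $X,Y$ of size at least $m$.

An $(n,d,\lambda)$-graph is $(d/n,\lambda)$-bijumbled, and bijumbled graphs are jumbled. We call $G$ *$\Delta$-universal* if it contains every $n$-vertex graph of maximum degree at most $\Delta$.

### Previous results

The following results assume minimum degree $\Omega(pn)$.

**Clique factors** ($t\ge3$, $t\mid n$). Han, Kohayakawa, Morris and Person [9] found $K_t$-factors in jumbled graphs with $\beta\le\varepsilon p^tn$. For bijumbled graphs, Nenadov [15] obtained $\beta\le\varepsilon p^{t-1}n/\log n$, and Morris [14] obtained the best known condition, $\beta\le\varepsilon p^{t-1}n$. This is sharp for $t=3$ by Alon [3], and for $t=4$ by Han, Ihringer and Van Maldeghem [8].

**Universality.** Bijumbled graphs with $\beta\le\varepsilon p^2n$ are $2$-universal [10, 14]. For $\Delta\ge3$, the best condition I know of is $\beta\le\varepsilon p^{(3\Delta+1)/2}n$, from the sparse blow-up lemma of Allen, Böttcher, Hàn, Kohayakawa and Person [2].

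**Powers of Hamilton cycles.** The same authors [1] found the $k$th power of a Hamilton cycle in bijumbled graphs with $\beta\le\varepsilon p^{5/2}n$ for $k=2$, and with $\beta\le\varepsilon p^{3k/2}n$ for $k\ge3$.

### New results

**Theorem 1.** *For all $\Delta\ge2$ and $c>0$ there is $\varepsilon>0$ such that the following holds. If $G$ is $(p,\varepsilon p^{\Delta-1}n)$-dense, has minimum degree at least $cpn$, and $p^\Delta n\ge\varepsilon^{-1}\log n$, then $G$ is $\Delta$-universal.*

**Corollary 2.** *For all $t\ge3$ and $c>0$ there is $\eta>0$ such that every $(p,\eta p^{t-1}n)$-jumbled graph with minimum degree at least $cpn$ is $(t-1)$-universal. In particular, this holds for $(n,d,\lambda)$-graphs with $d>0$ and $\lambda\le\eta d^{t-1}/n^{t-2}$.*

A $K_t$-factor has maximum degree $t-1$, so Corollary 2 contains the main theorems of [9] and [14]. Compared with [14], it has a weaker hypothesis and a stronger conclusion. The proof uses neither theorem. The exponent $t-1$ is optimal for $t=3,4$. For $t\ge5$ it matches the best known exponent forcing a single $K_t$, whose optimality remains open.

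**Theorem 3.** *For all $k\ge2$ and $c>0$ there is $\varepsilon>0$ such that the following holds. Suppose that $G$ has minimum degree at least $cpn$, and that $e(X,Y)=(1\pm\varepsilon)p|X||Y|$ for all disjoint $X,Y$ with $|X|\ge\varepsilon p^kn$ and $|Y|\ge\varepsilon p^{k-1}n$. Then $G$ contains the $k$th power of a Hamilton cycle.*

The edge condition holds in every $(p,\varepsilon^2p^{k+1/2}n)$-bijumbled graph. So for $k\ge3$ the exponent $3k/2$ of [1] drops to $k+\frac12$.

**Theorem 4.** *For $k\in\{2,3\}$ there are arbitrarily large $(n,d,\lambda)$-graphs with $d=\Theta(n^{1-1/(2k)})$ and $\lambda=O((d/n)^{k+1/2}n)$ that contain no $k$th power of a Hamilton cycle.*

Thus triangle factors and squares of Hamilton cycles require different exponents, namely $2$ and $5/2$. This answers Question 21 of [1] in the negative.

### Sources of ideas and conventions

Random greedy embedding followed by a final matching comes from the blow-up lemma [12, 2]. Robustly matchable bipartite graphs come from Montgomery [13]. In Theorem 1 we balance the candidate sets, and we extract a robustly matchable graph from a random partial embedding instead of embedding a prescribed one.

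Theorem 3 follows the reservoir method of [1], with an absorber of the type used in [7]. It also uses a local-to-global argument from high-dimensional expansion (compare [5]) and rounding in the style of [4]. As in [9], it ends with a hypergraph version of Hall's theorem.

We write $\deg(v,Y)=|N(v)\cap Y|$. The notation $a\ll b$ means that $a$ is sufficiently small in terms of $b$ and the constants to its right. We use the Chernoff–Hoeffding bounds freely, including the following martingale form. If $X_i\in[0,\tau]$ are revealed successively and their conditional expectations always sum to at most $b\le1$, then
$$\Pr\Big(\sum X_i>b+\delta\Big)\le e^{-\delta^2/(3\tau)}\qquad(0<\delta\le1).\tag{1}$$

## 2. Universality

Choose constants
$$\varepsilon\ll\mu\ll\delta\ll1/T\ll\gamma\ll\alpha\ll c,1/\Delta .$$
Let $G$ be as in Theorem 1; the last hypothesis makes $n$ large. Let $H$ have $n$ vertices and maximum degree at most $\Delta$. Put $m=\lceil\varepsilon p^{\Delta-1}n\rceil\le2\varepsilon p^{\Delta-1}n$. Then
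$$|Y|\ge2m\ \Longrightarrow\ \text{fewer than }m\text{ vertices }v\text{ have }\deg(v,Y)<p|Y|/2.\tag{2}$$
Otherwise a set $X$ of $m$ such vertices and the set $Y\setminus X$ would contradict denseness.

### 2.1 One round of embedding

A *state* consists of the following data.

- An embedding $\varphi$ of an induced subgraph of $H$ into $G$. Every other vertex of $H$ is either *postponed* or *waiting*.
- A partition of the waiting vertices into *classes*. Distinct vertices of a class are at distance at least $3$ in $H$.
- For each waiting $y$, a *candidate set* $C_y$ of unused vertices of $G$, each adjacent to the images of all embedded neighbours of $y$.

Let $d(y)$ be the number of embedded neighbours of $y$. The state is *$\rho$-rich* if $|C_y|\ge\rho p^{d(y)}n$ for all waiting $y$. The *load* of a class $S$ at $w\in V$ is
$$\sum_{y\in S:\ w\in C_y}\frac{(1+\gamma)^{\Delta-d(y)}}{|C_y|}.$$
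The load of the state is the maximum over all $S$ and $w$.

**Lemma 5.** *Suppose a state is $\rho$-rich and has load at most $1/s$, where $\rho\ge\mu$ and $10/\gamma\le s\le T$. Then we can embed any one class $S$ into its candidate sets, and shrink the other candidate sets, so that the new state is $\delta^2\rho$-rich and has load at most $1/(s-1-\gamma)$. If $y$ has no neighbour in $S$, then $C_y$ loses only newly used vertices.*

*Suppose also that $d(x)<\Delta$ for all $x\in S$, and that we are given at most $2^n$ families $(A_x)_{x\in S}$ of sets of size at most $m$. Then we can ensure that, for each family, fewer than $\mu^2n$ vertices $x$ have $\varphi(x)\in A_x$.*

*Proof.* **Balancing.** Let $y$ be a waiting neighbour of $x\in S$. Then $x$ is the only neighbour of $y$ in $S$. Also $d(x),d(y)<\Delta$, so $|C_x|,|C_y|\ge\mu p^{\Delta-1}n\ge2m/\delta$. Put
$$h=\lceil\delta p|C_y|/2\rceil,\qquad a=h|C_x|/|C_y|\ge\delta\mu p^\Delta n/2\ge1/\delta .$$
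We greedily assign to vertices $u\in C_x$ sets $C_{y,u}\subseteq C_y\cap N(u)$ of size $h$. A vertex of $C_y$ is *full* once it lies in at least $a$ of these sets, and it is then not used again.

While at most $(1-\delta)|C_x|$ sets have been assigned, at least $\delta|C_y|$ vertices are not full, so (2) lets us continue. Thus all but $\delta|C_x|$ vertices $u$ receive a set, and each vertex lies in at most $a+1\le(1+\delta)a$ sets.

Let $C_x^*$ consist of those $u\in C_x$ that receive a set for every waiting neighbour of $x$. Then $|C_x^*|\ge(1-\Delta\delta)|C_x|$.

**Embedding.** Take the vertices $x\in S$ in turn, and choose $\varphi(x)$ uniformly among the unused vertices of $C_x^*$. Abort if more than $2|C_x|/s$ vertices of $C_x$ are already used; all later random contributions are then taken to be zero. Given the past, each value of $\varphi(x)$ has probability at most
$$\frac1{(1-\Delta\delta-2/s)|C_x|}\le\frac{1+\gamma/3}{|C_x|}.\tag{3}$$
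Put $C'_y=C_{y,\varphi(x)}$ if $y$ has a neighbour $x\in S$, and $C'_y=C_y$ otherwise. We claim that the following hold with high probability.

(a) In each of the sets $C_y$ and $C_{y,u}$, the proportion of vertices used is at most $(1+\gamma/3)/s+\delta$.

(b) Computed with the sets $C'_y$ and the new values of $d(y)$, each remaining class has load at most $1/s+\delta$ at each $w$.

For (a), the conditional expectations of the increments sum to at most $(1+\gamma/3)/s$, by (3) and the load bound.

For (b), each $x\in S$ has at most one neighbour $y$ in a given class. If $w\in C_y$, the conditional expectation of the new contribution of $y$ at $w$ is at most
$$\frac{(1+\gamma)^{\Delta-d(y)-1}}h\cdot(1+\delta)a\cdot\frac{1+\gamma/3}{|C_x|}\le\frac{(1+\gamma)^{\Delta-d(y)}}{|C_y|},$$
which is its old contribution.

There are $O(n^2)$ sums in (a) and (b). All increments are at most $4/(\delta\mu p^\Delta n)\le4\varepsilon/(\delta\mu\log n)$. So (1) proves the claim.

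By (a), the process does not abort. Delete the used vertices from the sets $C'_y$. Each keeps at least half its vertices, which gives the richness. Since $\delta T^2\ll\gamma$, the new load is at most
$$\frac{1/s+\delta}{1-(1+\gamma/3)/s-\delta}\le\frac1{s-1-\gamma}.$$

Finally, if $d(x)<\Delta$, then (3) bounds the conditional probability of $\varphi(x)\in A_x$ by $4\varepsilon/\mu$. So the last assertion fails with probability at most $4^n(4\varepsilon/\mu)^{\mu^2n}\le2^{-n}$. ∎

### 2.2 A robust matching lemma

**Lemma 6.** *Let $F$ be a bipartite graph with sides $I$ and $V$, with an edge between any two $g$-sets on opposite sides. Let $Z\subseteq V$, and suppose $|I|,|Z|\ge4g$. Then there are $I_0\subseteq I$ and $B\subseteq V$, both of size less than $g$, with the following property. Whenever*
$$Z\setminus B\subseteq V^*\subseteq V\setminus B\quad\text{and}\quad|V^*|=|I\setminus I_0|,$$
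*there is a perfect matching between $I\setminus I_0$ and $V^*$.*

*Proof.* Start with $I_0=B=\emptyset$ and repeat the following moves, using sets $S$ with $1\le|S|\le g$.

- If $S\subseteq I\setminus I_0$ has fewer than $|S|$ neighbours in $Z\setminus B$, add $S$ to $I_0$.
- If $S\subseteq V\setminus B$ has fewer than $|S|$ neighbours in $I\setminus I_0$, add $S$ to $B$.

Suppose $I_0$ is the first to reach size $g$. At that moment $|I_0|<2g$, and $I_0$ has at most $|I_0|+|B|<3g$ neighbours in $Z$. This contradicts the hypothesis. Likewise $B$ cannot be first. So the process stops with $|I_0|,|B|<g$.

Suppose $S\subseteq I\setminus I_0$ has fewer than $|S|$ neighbours in $V^*$. Then $S'=V^*\setminus N(S)$ has at most $|V^*|-|S|<|S'|$ neighbours in $I\setminus I_0$. No move is available, so $|S|,|S'|>g$. But there is no edge between $S$ and $S'$, a contradiction. Hall's theorem now gives the matching. ∎

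### 2.3 Proof of Theorem 1

**Set-up.** Greedily choose disjoint sets $I,J\subseteq V(H)$ of size $\lceil\alpha n\rceil$ such that the vertices of $I\cup J$ are pairwise at distance at least $5$. Postpone $I$. Let $D_i$ be the set of vertices at distance exactly $i$ from $I$.

A random partition gives $V=U\cup W_1\cup W_2\cup Z$, where each of $W_1,W_2,Z$ has size between $\gamma n$ and $2\gamma n$, and $\deg(v,W_1)\ge c\gamma pn$ for every $v$.

Give every vertex outside $I$ the candidate set $U$. Properly colour the square of $H$ with $\Delta^2+1$ colours. Refine this colouring of $V(H)\setminus I$ into classes of size at most $b=\lfloor|U|/((1+\gamma)^\Delta T)\rfloor$, each contained in $D_1$, contained in $D_2$, or disjoint from both. This needs at most $(1-\alpha)n/b+3(\Delta^2+1)$ classes. The state is $\delta$-rich and has load at most $1/T$.

Each application of Lemma 5 is a *round*. We shall create at most $\Delta^2+1+2\Delta$ further classes, each $\delta$-rich and of load at most $1/T$ when created. We shall also count one other operation as a round. The total number $r$ of rounds therefore satisfies $(1+\gamma)r\le(1-\alpha/2)T$.

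After $j$ rounds the state will be $\delta^{2j+1}$-rich, with load at most $1/(T-(1+\gamma)j)$. Since $\delta^{2T+1}\ge\mu$ and $\alpha T/2\ge10/\gamma$, Lemma 5 always applies.

**Step 1: embed $D_1$.** For $Y\subseteq V$ with $|Y|\ge\mu n$ and $x\in I$, let $Y_x$ be the set of vertices of $Y$ adjacent to the images of all currently embedded neighbours of $x$. Call $x$ *good for $Y$* if $|Y_x|\ge(p/2)^{d(x)}|Y|$. Initially every $x$ is good.

Embed the classes $S\subseteq D_1$ one at a time. Each $y\in S$ has a unique neighbour $x\in I$, and distinct vertices of $S$ have distinct such neighbours. For each $Y$, define
$$A_y=\{v:\deg(v,Y_x)<p|Y_x|/2\}$$
if $x$ is good for $Y$, and $A_y=\emptyset$ otherwise. Since $d(x)<\Delta$, (2) gives $|A_y|<m$. Also $d(y)<\Delta$. Using these families in Lemma 5, we ensure that for each $Y$ fewer than $\mu^2n$ vertices stop being good in each round.

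Once $D_1$ is embedded, define a bipartite graph $F$ between $I$ and $V$ by joining $x$ to every vertex adjacent to all of $\varphi(N_H(x))$. Since $T\mu^2<\mu$, any two sets of size $\lceil\mu n\rceil$ on opposite sides span an edge. Lemma 6 gives sets $I_0$ and $B$ of size at most $\mu n$.

It now suffices to embed everything outside $I\setminus I_0$ so that the neighbours of $I\setminus I_0$ keep their images, all of $B$ is used, and no vertex of $Z\setminus B$ is used. The matching from Lemma 6 then completes the embedding.

**Step 2: clear $B$ from the candidate sets.** Undo the embedding of the neighbours of $I_0$, and declare these neighbours and $I_0$ to be waiting. The vertices within distance $2$ of $I_0$ now have no embedded neighbours. Move them into $\Delta^2+1$ new classes, with the unused part of $U\setminus B$ as candidate set. These classes have load $O(\Delta^2\mu)\le1/T$.

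Every other waiting vertex outside $D_2$ has a candidate set of size at least $|U|-|D_1|\ge n/2$. Delete $B$ from these sets. This multiplies loads by at most $1/(1-2\mu)$, and we count it as one round.

Now embed what remains of the original classes in $D_2$. Afterwards every candidate set lies in $U\setminus B$.

**Step 3: cover $B$.** Put $h=\lceil\gamma^2pn\rceil$. We first describe an operation called *pinning $L$ using $W$*. It requires that:

- $L\subseteq B$ consists of unused vertices that lie in no candidate set;
- $W$ is a set of at least $\gamma n/2$ unused vertices, disjoint from $L$;
- $\deg(v,W)\ge h$ for all $v\in L$.

We choose $h$-sets $C(v)\subseteq N(v)\cap W$ for $v\in L$ as follows. While at least $m$ vertices of $L$ lack a set, consider the $\lceil|W|/2\rceil$ vertices of $W$ that lie in the fewest sets so far. Each lies in at most $2|L|h/|W|$ sets. By (2), some remaining $v$ has $h$ neighbours among them, and we take these as $C(v)$. Choose the last sets, fewer than $m$ in number, arbitrarily. Each vertex then lies in at most $2|L|h/|W|+m$ sets.

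Map $|L|$ unembedded vertices of $J$ bijectively onto $L$. If $z$ is mapped to $v$, give each neighbour of $z$ the candidate set $C(v)$. Move these neighbours into $\Delta$ new classes, each containing at most one neighbour of each $z$.

In both applications below, every previously embedded vertex is within distance $2$ of $I$ or within distance $1$ of a previously embedded vertex of $J$. So $z$ is the only embedded neighbour of each of its neighbours, and we obtain a valid state. The new classes are $\delta$-rich and have load at most
$$\frac2h\Big(\frac{2|L|h}{|W|}+m\Big)\le\frac{8\mu}\gamma+\frac{4\varepsilon}{\gamma^2}\le\frac1T.$$
Here we used $m\le2\varepsilon pn$, which holds because $\Delta\ge2$.

Now let $X=\{v\in B:\deg(v,W_2\setminus B)<h\}$. By (2), $|X|<m$, so every vertex has at least $c\gamma pn-m\ge h$ neighbours in $W_1\setminus X$. Pin the unused part of $X$ using $W_1\setminus X$, and immediately embed the new classes. All candidate sets again lie in $U\setminus B$. Next pin the unused part of $B$ using $W_2\setminus B$.

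Finally, embed all remaining classes. All of $B$ is used and no vertex of $Z\setminus B$ is used, as required. ∎

### 2.4 Proof of Corollary 2

Put $\Delta=t-1$ and $\beta=\eta p^\Delta n$. For disjoint $X,Y$, jumbledness gives
$$e(X,Y)\ge p|X||Y|-2\beta(|X|+|Y|).$$
So $G$ is $(p/2,8\beta/p)$-dense. For small $\eta$, Theorem 1 applies with $p/2$ in place of $p$ once we check its last hypothesis.

If $n<1/(2\eta)$, then $\beta<p/2$, which forces $G$ to be complete. So we may assume that $n$ is large. The hypothesis is then clear if $p\ge1/4$.

Suppose $p<1/4$. Applying jumbledness to one edge gives $\beta\ge3/8$, so $p\ge n^{-1/2}$. The edge density $q$ of $G$ satisfies $|q-p|\binom n2\le\beta n$, so $q=(1\pm4\eta)p$. By [6], a graph of density $q$ with $2/(n-1)<q<1/2$ has a set $X$ with
$$\Big|e(X)-q\tbinom{|X|}2\Big|=\Omega(\sqrt{qn^3}).$$
The left side is at most $2\beta n$. Hence $p^\Delta n\ge\beta=\Omega(n^{1/4})$, which suffices. ∎

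## 3. Powers of Hamilton cycles

We now prove Theorem 3, with fresh constants $1/n\ll\varepsilon\ll\gamma\ll c,1/k$ and with $c\le1$. We may assume $n$ is large, since decreasing $\varepsilon$ strengthens the hypothesis and forces graphs of bounded order to be complete. Implicit constants depend only on $k$. A *$k$-path* is the $k$th power of a path.

Put $m=\lceil\varepsilon p^kn\rceil$. If $|Y|\ge\max(\sqrt\varepsilon p^{k-1}n,1/\varepsilon)$, then
$$\text{all but at most }2m\text{ vertices }v\text{ have }\deg(v,Y)=(1\pm3\sqrt\varepsilon)p|Y|.\tag{4}$$
Otherwise take a set $X$ of $m$ vertices that fail in the same direction. Since $m\le2\sqrt\varepsilon|Y|$ and $m-1\le\sqrt\varepsilon p|Y|$, the pair $X$, $Y\setminus X$ contradicts the hypothesis.

We also have $p^{k+1}n\ge1$. Otherwise $pm<1/6$, and (4) gives $m$ vertices of degree at most $2pn$. Together they have at most $n/3$ neighbours, again contradicting the hypothesis. Setting $\theta=n^{-1/(100(k+1))}$, we obtain
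$$p^kn\ge\theta^{-100},\qquad m\le2\varepsilon p^kn.$$

### 3.1 Expanding complexes

A *complex* is a nonempty family of cliques of size at most $k+1$, called *faces*, that is closed under taking subsets. For a face $S$, let $\Gamma(S)$ be the set of $v\notin S$ such that $S+v$ is a face. For $|S|<k$, let $A_S$ be the adjacency matrix of the graph on $\Gamma(S)$ in which distinct $u,v$ are joined when $S+u+v$ is a face. From now on $J$ denotes an all-ones matrix.

The complex is *$(N,\delta)$-expanding* if

- **(E1)** $|\Gamma(S)|=(1\pm\delta)p^{|S|}N$ for all faces with $|S|\le k$;
- **(E2)** $\|A_S-pJ\|\le\delta p^{|S|+1}N$ for all faces with $|S|<k$.

For $|U|\ge\gamma n/2$, define the complex $\mathcal X_U$ as follows. A clique in $U$ of size at most $k+1$ is a face if each of its subsets of size $j\le k$ has $(1\pm3\sqrt\varepsilon)^jp^j|Y|$ common neighbours in $Y$, for both $Y=U$ and $Y=V$. Write $\mathcal X=\mathcal X_V$, so $\mathcal X_U\subseteq\mathcal X$. By (4), for $S\in\mathcal X_U$ with $|S|\le k$,
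$$\text{all but }O(m)\text{ common neighbours of }S\text{ in }U\text{ lie in }\Gamma(S).\tag{5}$$

**Lemma 7.** *The complex $\mathcal X_U$ is $(|U|,\gamma)$-expanding. Moreover, in $\mathcal X$ every vertex $x$ satisfies $\sum_y|A_\emptyset^2(x,y)-p^2n|\le\gamma p^2n^2$.*

*Proof.* In this proof $o(1)$ refers to $\varepsilon\to0$ with $\gamma$ fixed. By (5), (E1) holds with error $o(1)$.

Let $|S|<k$, $A=A_S$ and $h=|\Gamma(S)|$. The row sums of $A$ are $(1+o(1))ph$, and $m=o(ph)$. For $Y\subseteq\Gamma(S)$ with $|Y|\ge\sqrt\varepsilon p^{k-1}n$, sum over the middle vertex of a two-step walk. By (4) and (5),
$$\sum_{y\in Y}A^2(x,y)=p^2h|Y|+o(p^2h^2).$$
By monotonicity this also holds for smaller $Y$. Hence $\sum_y|A^2(x,y)-p^2h|=o(p^2h^2)$, which gives the second assertion.

The entries of the symmetric matrix $(A-pJ)^2$ are $A^2(x,y)-p^2h+o(p^2h)$. Its absolute row sums, and hence its norm, are $o(p^2h^2)$. This gives (E2). ∎

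### 3.2 Bridges

Consider any $(N,O(\gamma))$-expanding complex with $N\ge\theta n$. A *block* is an ordered face of size $k$, and $\bar e$ denotes the reverse of $e$. The *walk* repeatedly appends a uniformly random element of $\Gamma(e)$, where $e$ consists of its last $k$ vertices.

Start the walk from the distribution $\pi(e)\propto|\Gamma(e)|$. Then any $k+1$ consecutive vertices form a uniformly random ordered face, and the reversed walk obeys the same rule. By (E1), $\pi(e)=\Theta(p^{-\binom k2}N^{-k})$.

Let $T$ be the transition matrix on blocks for $k$ steps, and let $T^*$ be its time reversal. Write $e\to f$ if $T(e,f)>0$.

**Lemma 8.** *There is an integer $\ell=O(\log(2/p))$, depending only on $p$ and $k$, such that every product $M$ of at least $\ell$ factors from $\{T,T^*\}$ satisfies $M(e,f)=(1\pm\frac12)\pi(f)$ for all $e,f$.*

*Proof.* Take a uniformly random ordered face of size $k+1$. Condition on at most $k-1$ coordinates, forming a face $S$, and let $Z,Z'$ be two other coordinates. Put $h=|\Gamma(S)|$.

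By (E1), the transition probabilities from $Z'$ to $Z$ are $(1+O(\gamma))A_S(x,y)/(ph)$, and the marginal probabilities are $(1+O(\gamma))/h$. The matrix of their differences is $(A_S-pJ)/(ph)$ plus a matrix with absolute row and column sums $O(\gamma)$. So (E2) gives, for every function $g$,
$$\operatorname{Var}\mathbb E[g(Z)\mid Z']\le O(\gamma^2)\operatorname{Var}g(Z).\tag{6}$$
By revealing coordinates one at a time and adding the variances of the martingale increments, we see that (6) also holds when $Z'$ is any set of coordinates other than $Z$.

Let $X_1,\dots,X_{2k}$ be the stationary walk. Let $g$ be a function of $(X_{k+1},\dots,X_{2k})$ with mean $0$ and $L^2$-norm $1$. Put $g_j=\mathbb E[g\mid X_{k+1},\dots,X_{k+j}]$, so $g_0=0$ and $g_k=g$. By the Markov property,
$$\mathbb E[g_j\mid X_1,\dots,X_{k+j-1}]=\mathbb E[g_j\mid X_j,\dots,X_{k+j-1}].$$
By (6), applied conditionally on $X_{k+1},\dots,X_{k+j-1}$, this differs from $g_{j-1}$ by $O(\gamma)$ in $L^2$. Conditioning on $X_1,\dots,X_k$ and summing over $j$ gives $\|Tg\|=O(\gamma)\le\frac12$.

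Thus $T$ and its adjoint $T^*$ have norm at most $\frac12$ on mean-zero functions in $L^2(\pi)$. Their entries at $(e,f)$ are $O((p^kN)^{-k})=O(p^{-k^2})\pi(f)$. For a product $M$ of $j$ factors, use the entry bound on the two outer factors and the norm bound on the others. This gives $|M(e,f)/\pi(f)-1|=O(p^{-k^2}2^{-j})$. ∎

Put $r=4\ell+1$. A *bridge* from $e$ to $f$ is a Markov chain $e=Y_0,\dots,Y_r$ with prescribed transition matrices from $\{T,T^*\}$, conditioned on $Y_r=f$. It is *forward* if all the matrices are $T$.

Suppose $j-i\ge\ell$. By Lemma 8, the law of $(Y_0,\dots,Y_i,Y_j,\dots,Y_r)$ is pointwise at most three times the law of two independent unconditioned chains, one run from $e$ and the other run backwards from $f$. Any two positions avoid the interior of some such interval $[i,j]$. This has two consequences.

- **(B1)** The vertex at a given position in $Y_1,\dots,Y_{r-1}$ equals a prescribed vertex, or the vertex at another given position, with probability $O(1/(p^kN))=O(\theta^{99})$.
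- **(B2)** In a forward bridge, the law of $Y_i$ is at most $3T^i(e,\cdot)+3(T^*)^{r-i}(f,\cdot)$.

Since $\ell=O(\log n)$, (B1) lets us choose a bridge whose interior vertices are distinct and avoid any given $O(\ell^2)$ vertices.

### 3.3 The reservoir path

Choose disjoint random sets $W$ and $R$, placing each vertex in them with probabilities $\gamma$ and $\theta$ respectively. With high probability $|W|=(1\pm0.1)\gamma n$, $|R|\le2\theta n$, every vertex has at least $c\gamma pn/2$ neighbours in $W$, and in $\mathcal X$
$$|\Gamma(S)\cap W|\le2\gamma p^{|S|}n,\qquad|\Gamma(S)\cap R|=(1\pm2\gamma)\theta p^{|S|}n\qquad(|S|\le k).\tag{7}$$

We use the following consequence of Tropp's theorem on random principal submatrices [17]. Let $M$ be a symmetric matrix of order at most $n$, with entries in $[-1,1]$ and columns of Euclidean norm at most $b$. Let $M_R$ keep each index independently with probability $\theta$. Then, for $q\ge2\log n$,
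$$(\mathbb E\|M_R\|^q)^{1/q}=O(q+b\sqrt q+\theta\|M\|).$$
Apply this to each $A_S-pJ$, with $b^2=O(p^{|S|+1}n)$ and $q=2k\log n$. By Markov's inequality and a union bound, the induced complex $\mathcal X[R]$ is $(\theta n,O(\gamma))$-expanding with high probability.

Fix $W$ and $R$ with all these properties. Let $B$ be the set of at most $2m$ vertices not in $\mathcal X$.

**Lemma 9.** *There is a $k$-path $P_0$ with $B\cup R\subseteq V(P_0)\subseteq B\cup R\cup W$ whose ends are blocks of $\mathcal X$, such that for every $R'\subseteq R$ the set $V(P_0)\setminus R'$ is spanned by a $k$-path with the same ends.*

*Proof.* We treat the vertices of $B\cup R$ one at a time. Each consumes $O(\ell^2)$ vertices from an available set $U$, initially $W\setminus B$. Since $p\ell^2=O(1)$ and $\theta\ell^2=o(1)$, we always have $|U|\ge\gamma n/2$.

As in [1], always treat a vertex $v$ with the fewest neighbours in $U$. Put $\tau=c\gamma pn/8$. Initially all vertices have at least $\tau$ neighbours in $U$, and by (4) at most $2m$ vertices ever fall below $\tau$. A vertex that does so therefore waits at most $2m$ steps. So, at the turn of $v$, the set $Y=N(v)\cap U$ has size at least $\tau-O(m\ell^2)\ge\tau/2$.

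Choose distinct $x_1,\dots,x_{2k}\in Y$ greedily so that any at most $k$ consecutive ones form a face of $\mathcal X_U$, and any $j<k$ consecutive ones have at least $(p/2)^j|Y|$ common neighbours in $Y$. Each step has at least $(p/2)^{k-1}\tau/2$ candidates, of which (4) and (5) exclude only $O(m)$. With $a_0=(x_1,\dots,x_k)$ and $b_0=(x_{k+1},\dots,x_{2k})$, the sequence $a_0\,v\,b_0$ is a $k$-path.

Put $q=2\ell$. In $\mathcal X_U$, take an alternating bridge
$$a_0\to b_1\leftarrow a_1\to b_2\leftarrow\cdots\leftarrow a_q\to b_0$$
and forward bridges $b_i\leadsto a_{i+1}$ for $0\le i<q$, with all new vertices distinct. As $q$ is even, the two $k$-paths
$$a_0\,v\,b_0\leadsto a_1b_1\leadsto\cdots\leadsto a_qb_q,$$
$$a_0b_1\leadsto a_2b_3\leadsto\cdots\leadsto a_qb_0\leadsto a_1b_2\leadsto\cdots\leadsto a_{q-1}b_q$$
have the same ends, and their vertex sets differ only in $v$.

It remains to attach this piece to the path built so far, if there is one. That path ends in a block of $\mathcal X_{U'}$, where $U'$ is the previous available set. Extend it in $\mathcal X_{U'}$ by $k$ new vertices that form a block of $\mathcal X_U$. This is possible because, by (5), each step excludes only $O(m+\ell^2)$ of at least $\gamma p^kn/4$ candidates. Join this block to $a_0$ by a forward bridge on new vertices. ∎

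### 3.4 Covering almost all other vertices

Put $V'=V\setminus V(P_0)$ and $n'=|V'|$. By (7), $\mathcal X[V']$ satisfies (E1) with $N=n$ and error $O(\gamma)$.

**A measure with uniform marginals.** Take a uniformly random ordered $(k+1)$-face of $\mathcal X[V']$. Let $\sigma$ be the law of one coordinate, and let $K$ be the transition matrix from one coordinate to another. Then
$$\sigma(y)=(1+O(\gamma))/n,\qquad K(x,y)=(1+O(\gamma))A_\emptyset(x,y)/(pn).$$
By (7), only $O(\gamma p^2n^2)$ two-step walks in $A_\emptyset$ from $x$ leave $V'$. So Lemma 7 gives $\sum_y|K^2(x,y)-\sigma(y)|=O(\gamma)$. Hence $\|K^2g\|_\infty=O(\gamma)\|g\|_\infty$ whenever $g$ has $\sigma$-mean zero.

The function $b(v)=1/(n'\sigma(v))-1$ has $\sigma$-mean zero and is $O(\gamma)$. Thus $u=\sum_{j\ge0}(-kK)^jb$ converges, is $O(\gamma)$, and satisfies $u+kKu=b$. Multiply the probability of each ordered face $(z_0,\dots,z_k)$ by $1+\sum_iu(z_i)$. This gives a symmetric probability measure $\mu$ with vertex marginals $\sigma(v)(1+b(v))=1/n'$.

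For an ordered face $e$ of size $j$, let $\mu(e)$ denote its marginal probability. Then $\mu(e)=\Theta(p^{-\binom j2}n^{-j})$. For $j\le k$, the conditional probability $\mu(v\mid e)$ that the next coordinate is $v$ is at most $2\theta^{100}$.

**Layers.** Put $L=\lceil\theta^{-2}\rceil$ and $\xi=\theta^6$. A uniformly random partition $V'=V_1\cup\dots\cup V_L$ satisfies, with high probability,
$$\mu(V_i\mid e)=(1\pm\xi)/L,\qquad|\Gamma(S)\cap V_i|\le2p^{|S|}n/L\tag{8}$$
for all $i$ and all faces $e$ of $\mathcal X[V']$ and $S$ of $\mathcal X$ of size at most $k$. Fix such a partition.

With $j=\min(i,k)$, let $\Omega_i$ be the set of ordered faces in $V_{i-j+1}\times\dots\times V_i$, and put $\nu_i(e)=n'L^{j-1}\mu(e)$ for $e\in\Omega_i$. Then $\nu_1\equiv1$. By (8), the faces ending in a given $v\in V_i$ have total $\nu_i$-weight $1+O(\xi)$.

For $e\in\Omega_i$ and $v\in\Gamma(e)\cap V_{i+1}$, let $e^v\in\Omega_{i+1}$ be obtained by appending $v$, and dropping the first entry if $i\ge k$. Define a matrix $Q_i$ whose nonzero entries are
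$$Q_i(e,e^v)=q_iL\,\mu(v\mid e),\qquad q_1=1-\theta^3,\quad q_i=1-\xi\ \ (i>1).$$
Its row sums lie in $[1-2\theta^3,1]$. By (8) and symmetry, $\nu_iQ_i=q_i(1\pm\xi)\nu_{i+1}$. So the vectors $\rho_i=\nu_1Q_1\cdots Q_{i-1}$ satisfy
$$\rho_i=(1-\theta^3+O(\theta^4))\nu_i\qquad(i\ge2).\tag{9}$$

**Demand on the reservoir.** Let $e$ be a vertex or block of $\mathcal X$. The *$R$-walk* from $e$ repeatedly appends a uniformly random vertex of $\Gamma(S)\cap R$, where $S$ consists of the last $k$ vertices, or of all of them if there are fewer. After $k$ steps it is the walk on $\mathcal X[R]$.

For $w\in R$, let $f_w(e)$ be the expected number of times $w$ is appended in $k(r+1)$ steps. Then $f_w\le\theta^{98}$. We claim that
$$\sum_{v\in V_i}f_w(v),\qquad\sum_{e\in\Omega_i}\nu_i(e)f_w(e)\ \ (i\ge k),\qquad\sum_{e\in\Omega_k}\nu_k(e)f_w(\bar e)\qquad\text{are all }O(\ell\theta).\tag{10}$$

To see this, fix a block $b$ of $\mathcal X[R]$, and consider the total weight with which $b$ is the first block appended.

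- In the first sum, (8) gives at most $2p^kn/L$ possible starts. Each yields $b$ with probability $O(p^{-\binom{k+1}2}(\theta n)^{-k})$.
- In the other sums there are at most $(2p^kn/L)^k$ possible starts. Each has weight $O(L^{k-1}p^{-\binom k2}n^{1-k})$ and yields $b$ with probability $O((\theta p^kn)^{-k})$.

In all cases the total is $O(n/L)\pi(b)$, where $\pi$ is stationary for $\mathcal X[R]$. This bound persists along the walk. The stationary vertex marginals are $O(1/(\theta n))$, so (10) follows.

**Lemma 10.** *Let $x$ be a fractional matching in a bipartite graph with at most $2n$ vertices. Given at most $n^3$ edge weightings $g$ with values in $[0,\theta^{30}]$ and $g\cdot x\le2$, there is a matching $M$ with $|g(M)-g\cdot x|\le\xi$ for all of them.*

*Proof.* Round $x$ down to multiples of $2^{-j}$, where $j=\lceil3\log_2n\rceil$. This changes each value $g\cdot x$ by at most $1/n$. View the result as a multigraph of maximum degree at most $2^j$ in which each edge has mass $2^{-j}$.

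Pair up the edges at every vertex, leaving at most one unpaired. The pairings arrange the edges into chains and even cycles. Delete each edge independently with probability $\theta^7$. With high probability every remaining piece has at most $\theta^{-8}$ edges, and each value drops by $O(\theta^7)$.

In each piece independently, keep one of its two alternating halves at random and double its mass. Expectations are preserved, and each piece contributes at most $2\theta^{22}$ to each value. So with high probability each value changes by $O(\theta^7)$. The maximum degree is now at most $2^{j-1}$.

After $j$ such halvings we have a matching, with total error $O(\theta^7\log n)\le\xi$. ∎

**Lemma 11.** *There are disjoint $k$-paths in $V'$ whose first and last $k$ vertices are blocks of $\mathcal X$, such that there are fewer uncovered vertices of $V'$ than paths, and for every $w\in R$*
$$\sum_{\text{last blocks }e}f_w(e)+\sum_{\text{first blocks }e}f_w(\bar e)+\sum_{\text{uncovered }v}f_w(v)=O(\ell\theta).\tag{11}$$

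*Proof.* Call the following functions *tests*:

1. $e\mapsto Q_j(e,e^v)$ on $\Omega_j$, for $j<L$ and $v\in V_{j+1}$, taken to be zero if $v\notin\Gamma(e)$;
2. $f_w$ on $\Omega_j$ for $j\ge k$, and $e\mapsto f_w(\bar e)$ on $\Omega_k$;
3. the constant $L/n'$ on $\Omega_L$.

All take values in $[0,\theta^{30}]$. For a test $g$ on $\Omega_j$, (9) and (10) show that $\rho_jg=1-\theta^3+O(\theta^4)$ for types 1 and 3, and $\rho_jg=O(\ell\theta)$ for type 2.

We grow paths from $S_1=V_1$, one layer at a time. The set $S_i\subseteq\Omega_i$ records the ends of the paths that reach $V_i$. For every test $g$ on $\Omega_j$ with $j\ge i$, we maintain
$$|\mathbf 1_{S_i}Q_i\cdots Q_{j-1}g-\rho_jg|\le(i-1)\xi.\tag{12}$$
This holds for $i=1$.

Given $S_i$, the tests of type 1 show that $x(e,v)=Q_i(e,e^v)$ is a fractional matching between $S_i$ and $V_{i+1}$, and that every element of either side has weight at least $1-2\theta^3$. Apply Lemma 10 with the following weightings of $(e,v)$:

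- $(Q_{i+1}\cdots Q_{j-1}g)(e^v)$, for each test $g$ on $\Omega_j$ with $j>i$;
- $f_w(v)$ and, if $i\ge k$, $f_w(e)$, for each $w\in R$.

Extend the paths along the resulting matching; unmatched paths stop. The first weightings give (12) for $i+1$. The others show that the unmatched elements of $V_{i+1}$, and of $S_i$ when $i\ge k$, have total $f_w$-value at most $2\theta^3\cdot O(\ell\theta)+2\xi$. Summed over all layers, this is $O(\ell\theta^2)$.

Keep the paths with at least $k$ vertices. Their first blocks form $S_k$, and their last blocks are unmatched or lie in $S_L$. Every uncovered vertex is unmatched or lies in one of the first $k-1$ layers. So (10) and (12) give (11).

The test of type 3 gives $L|S_L|\ge(1-2\theta^3)n'$. Hence at most $2\theta^3n<|S_L|$ vertices are uncovered. ∎

### 3.5 Closing the cycle

Arrange $P_0$ and the paths of Lemma 11 cyclically, and assign the uncovered vertices to distinct gaps. Since $f_w\le\theta^{98}$, (11) remains true when the ends of $P_0$ are included.

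For a gap from a last block $e$ to a first block $f$, define a random *connector* as follows. Run $k$ steps of the $R$-walk from $e$ and from $\bar f$, obtaining blocks $b$ and $\bar a$. If no vertex is assigned to the gap, join $b$ to $a$ by a forward bridge in $\mathcal X[R]$.

If $v$ is assigned to the gap, run $k$ steps of the $R$-walk from $v$, and then extend by $k$ steps in the opposite direction. This gives a sequence $a'\,v\,b'$. Its possible outcomes are equally likely up to a constant factor, and the set of outcomes is closed under reversal. So the law of $\overline{a'}$ is at most a constant times the law of $b'$. Join $b$ to $a'$ and $b'$ to $a$ by forward bridges in $\mathcal X[R]$.

A connector uses at most $h=O(\ell)$ vertices of $R$. By (7) and (B1), they are distinct with probability $1-o(1)$. Condition on this event. By (B2), the connector then contains $w$ with probability $O(f_w(e)+f_w(\bar f)+f_w(v))$, where the last term is omitted if no vertex is assigned. By (11), these probabilities sum to $O(\ell\theta)$ over all gaps.

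Haxell's theorem [11] states the following. Families $\mathcal F_i$ of sets of size at most $h$ have pairwise disjoint representatives if, for every nonempty index set $I$, every set meeting all members of $\bigcup_{i\in I}\mathcal F_i$ has size greater than $(2h-1)(|I|-1)$.

Let $\mathcal F_i$ consist of the vertex sets in $R$ of the possible connectors for gap $i$. If $Z$ meets all connectors for the gaps in $I$, taking expectations gives $|I|\le O(\ell\theta)|Z|$. Since $\ell^2\theta=o(1)$, we get $|Z|>2h|I|$. So disjoint connectors exist.

Use Lemma 9 to remove their vertices in $R$ from $P_0$. The paths and connectors now form the $k$th power of a Hamilton cycle. This proves Theorem 3. ∎

## 4. Proof of Theorem 4

By [3] for $k=2$ and [8] for $k=3$, there are arbitrarily large $K_{k+1}$-free $(N,D,O(\sqrt D))$-graphs $F$ with
$$p:=D/N=\Theta(N^{-1/(2k-1)}).$$
Replacing each vertex by two nonadjacent twins, we may assume $N$ is even. Put $b=\lfloor N/(3D)\rfloor$ and $d=bD+1$.

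Let $S=V(F)$ and $W=V(F)\times[b-1]$. Define $G$ on $S\cup W\cup\{v,v'\}$ as follows.

- Place $F$ on $S$, and join $s\in S$ to $(x,i)\in W$ whenever $sx\in E(F)$.
- Add a matching of non-edges of $F$ covering exactly $N-2d$ vertices of $S$. It exists because the complement of $F$ has minimum degree at least $N/2$.
- Join $d$ of the remaining vertices of $S$ to $v$, and the other $d$ to $v'$.
- On $W$, place a $(d-D)$-regular graph with second eigenvalue $O(\sqrt d)$ in absolute value.

The last graph exists by Tikhomirov and Youssef [16]: for fixed $a>0$, a random $q$-regular graph on $M$ vertices with $M^a\le q\le M/2$ has $\lambda=O(\sqrt q)$ with high probability.

The graph $G$ is $d$-regular, with $d=\Theta(p^{1-2k})$ and $n=bN+2=\Theta(p^{-2k})$. Let $A$ be its adjacency matrix. The parts of $A-pJ$ have the following norms:

- $O(\sqrt D)$ on $S\times S$;
- $O(\sqrt{bD})$ on $S\times W$;
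- $O(\sqrt d)$ on $W\times W$, since $d-D=p|W|+1$;
- $O(\sqrt d)$ on the rows and columns of $v$ and $v'$.

Hence $\lambda\le\|A-pJ\|=O(\sqrt d)=O((d/n)^{k+1/2}n)$.

Suppose $v,x_1,\dots,x_k,y$ are consecutive on the $k$th power of a Hamilton cycle. No added matching edge meets $N(v)$, and $v'$ has no neighbour in $N(v)$. So $x_1,\dots,x_k$ form a clique of $F$, and $y\in S\cup W$ projects to a common neighbour of this clique in $F$. This gives a $K_{k+1}$ in $F$, a contradiction. ∎

The same construction shows that Theorem 3 is sharp for every $k$ for which such graphs $F$ exist.
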